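\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath, amssymb, amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RE}{\operatorname{Re}}
\numberwithin{equation}{section}

\begin{document}

\title[Rank-independent bounds for characters]{Rank-independent bounds for negative values of characters of compact Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\tableofcontents

\begin{abstract}
Let $\chi$ be a nontrivial irreducible character of a compact connected Lie group. We prove that $\min\RE\chi\le -c\,\chi(1)^c$ for an absolute constant $c>0$, with one necessary exception, the adjoint character of $SU(n)$. The bounds of Garibaldi--Guralnick--Rains and Etingof--Rains concern a fixed group and degenerate as the rank grows; ours does not depend on the group. The main new ingredient is a quantitative theorem on real zeros of Schur functions, which we derive from the Kadomtsev--Petviashvili equation.
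\end{abstract}

\section{Introduction}

\subsection{Negative values of characters}
Let $G$ be a compact connected Lie group and $\chi$ a nontrivial irreducible character of $G$. Since $\chi$ has mean zero, the number
$$
\eta=\eta(\chi):=-\min_{g\in G}\RE\chi(g)
$$
lies in $(0,\chi(1)]$. We ask how small it can be.

Serre determined $\eta$ for adjoint representations (\cite{Se1}; proofs are in \cite{GGR}). For simple $G$ it equals the rank if $-1$ belongs to the Weyl group. For $SU(n)$, however, the adjoint character is $|{\rm Tr}\,g|^2-1$, so $\eta=1$ although the degree is unbounded. Serre remarks that he does not know whether any other irreducible character of a simple group is real and $\ge -1$ (\cite{Se2}, Remark 1 after Probl\`eme 4.5).

\subsection{Bounds for a fixed group}
Garibaldi, Guralnick and Rains \cite{GGR} studied $\eta(\chi)$ for a fixed simple group $G$ and varying $\chi$. They introduced a constant $c(G)$ measuring the negativity of asymptotic characters and showed that it is positive. Etingof and Rains \cite{ER} proved that $\eta(\chi)\ge c(G)\chi(1)$ for all but finitely many $\chi$. They also showed that $c(G)\ge e^{-O(d\log d)}$, where $d=\dim G$, and that $c(SL_n)$ tends to zero at least exponentially.

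So there is no bound linear in $\chi(1)$ that is valid for all groups. Moreover, these estimates give $\eta>1$ only when $\chi(1)$ is at least exponential in $\dim G$. In large rank this leaves out the exterior powers of the defining representation, and all representations occurring in its first $d/\log d$ tensor powers.

\subsection{Main results}
We prove a bound in terms of the degree alone.

\begin{theorem}\label{main}
There is an absolute constant $c>0$ with the following property. Let $\chi$ be the character of a nontrivial irreducible representation of a compact connected Lie group. Assume that the image of the group is not $PSU(n)$ in its adjoint representation. Then
\begin{equation}\label{goal}
\eta(\chi)\ge c\,\chi(1)^c .
\end{equation}
\end{theorem}

A power of $\chi(1)$ is the correct order of magnitude, and the exponent cannot exceed $1/4$. Indeed, $\chi=|{\rm Tr}_{S^2\mathbb C^N}|^2-|{\rm Tr}_{\mathbb C^N}|^2$ is an irreducible character of $SU(N)$ of degree $\sim N^4/4$. With $y=|{\rm Tr}\,g|^2$ we have $\chi(g)\ge \frac14\max(y-N,0)^2-y\ge -N-1$.

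Only finitely many nontrivial representations of simple groups have a given dimension, so we obtain

\begin{corollary}\label{fin}
Let $K>0$. Apart from the adjoint characters of the groups $SU(n)$, there are only finitely many pairs $(G,\chi)$, with $G$ simple and simply connected and $\chi\ne1$ irreducible, such that $\RE\chi\ge -K$ on $G$.
\end{corollary}

For $K=1$ this answers Serre's question up to finitely many cases.

The hardest characters are those of classical groups whose Young diagrams are small compared with the rank. Such a character can be very close to a perfect square, and we must find a place where it is large and nevertheless changes sign. We use the fact that Schur functions are tau functions of the KP-II equation. A Schur function with no real zeros in a large box would give a smooth real solution on that box, and we show that such a solution cannot exist. This is in the spirit of the nonexistence of localized solitary waves for KP-II \cite{BS}, and uses the test function method of \cite{MP}. For diagrams with long rows we use the principal specialization, which was used in \cite{Se2} to produce zeros of characters. For diagrams with long columns we use an argument of Delsarte--Hoffman type.

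Section 2 reduces Theorem \ref{main} to these three ranges. Section 3 treats real zeros of Schur functions, and Sections 4, 5 and 6 treat the three ranges in turn.

\begin{remark}
Theorem \ref{main} is a nonabelian analogue of the polynomial bounds in Chowla's cosine problem (\cite{Be,JMTZ}). The methods are unrelated.
\end{remark}

\begin{remark}
Our exponent $c$ is effective but very small. We do not determine the best exponent, nor the possible exceptions in Corollary \ref{fin} for $K=1$.
\end{remark}

\section{Reduction to three ranges of highest weights}

The letters $c,C$ denote positive constants which may change from line to line. They are absolute, except that in Sections 5 and 6 they may depend on $\varepsilon_1$ and $\varepsilon_2$ respectively. Haar measures have mass $1$.

\subsection{Two general inequalities}
Let $\pi$ be a finite positive measure on $G$ with $\int\chi\,d\pi=0$. The positive and negative parts of $\RE\chi$ have equal integrals. So for any bounded function $\psi$,
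\begin{equation}\label{test}
\Big|\int\psi\,\RE\chi\,d\pi\Big|\le \sup|\psi|\int|\RE\chi|\,d\pi\le 2\eta\,\pi(G)\sup|\psi|.
\end{equation}

The next lemma is a crude form of known comparisons between the extrema of Laplace eigenfunctions (\cite{Kr,BQ}).

\begin{lemma}\label{liyau}
If $d=\dim G$ then $\eta\ge\frac12(10e)^{-d/2}\chi(1)$.
\end{lemma}

\begin{proof}
A bi-invariant metric on $G$ has nonnegative Ricci curvature, and $\Delta\chi=-E\chi$ with $E>0$. The function $U(g,t)=\eta+e^{-Et}\RE\chi(g)$ is a positive solution of the heat equation for $t>0$. The Li--Yau inequality \cite{LY} gives $U(1,t)\le10^{d/2}U(1,10t)$. For $t=d/2E$ we get $e^{-d/2}\chi(1)\le10^{d/2}(\eta+e^{-5d}\chi(1))$, which implies the lemma.
\end{proof}

\subsection{Reduction to classical groups}
If the center of $G$ acts nontrivially, then $\eta\ge\chi(1)/2$. So we may assume that it acts trivially. Then $\chi$ is a product of nontrivial irreducible characters $\chi_i$ of simple groups. If there are at least two factors and $\chi_1$ has the least degree, then $\eta(\chi)\ge\eta(\chi_1)\chi(1)^{1/2}$. The simple case of the theorem, together with $\eta=1$ for the adjoint character of $SU(n)$, gives $\eta(\chi_1)\ge c$. So we may assume that $G$ is simple.

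By Lemma \ref{liyau} we may further assume that $G$ is one of $SU(N)$, $SO(N)$, $Sp(N)$, where the dimension $N$ of the defining representation $V$ is as large as we wish. Put $n=\lfloor N/2\rfloor$.

Let $\Lambda$ be the highest weight of $\chi$ and $V_\Lambda$ the corresponding module. In type $A$ we normalize $\Lambda\in\mathbb Z^N$ by $\Lambda_{\lceil N/2\rceil}=0$ and write
$$
\Lambda=[\lambda,\mu]=(\lambda_1,\lambda_2,\dots,-\mu_2,-\mu_1)
$$
with partitions $\lambda,\mu$. In types $B,C,D$ we may assume that $\Lambda=\lambda$ is a partition (applying an outer automorphism in type $D$), and we put $\mu=\emptyset$. We follow \cite{Ma} for partitions and Schur functions. In all types
\begin{equation}\label{dimle}
\chi(1)\le s_\lambda(1^N)s_\mu(1^N).
\end{equation}

The weight $\Lambda$ is a sum of {\bf columns} $\varpi_l=(1^l,0,\dots,0)$, modulo constant vectors in type $A$. The {\bf depth} of $\varpi_l$ is $\min(l,N-l)$. Let $L=\lambda_1+\mu_1$ be the number of columns of $\Lambda$, and $\ell=\max(\ell(\lambda),\ell(\mu))$ their largest depth.

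For even $k$, let $H_k\subset G$ be the standard subgroup of the same type acting on $\mathbb C^{N-k}$. Let $g_0$ be a diagonal element acting on the complementary $\mathbb C^k$. If $k\le N/2$ and $\ell\le N/8$, then for $g_1\in H_k$
\begin{equation}\label{branch}
\chi(g_0,g_1)=\sum_{\alpha\subset\lambda,\ \beta\subset\mu}s_{\lambda/\alpha}(g_0)\,s_{\mu/\beta}(g_0^{-1})\,\chi_{[\alpha,\beta]}(g_1),
\end{equation}
where the $\chi_{[\alpha,\beta]}$ are distinct irreducible characters of $H_k$. This is the stable branching rule for universal characters (\cite{Ki,KT,Ko}). In type $A$ it holds on all of $U(k)\times U(N-k)$.

For $j\ge\ell(\alpha)$ the ratio $s_\alpha(1^{j+1})/s_\alpha(1^j)=\prod_i(1+\frac{\alpha_i}{j+1-i})$ decreases in $j$. Hence
\begin{equation}\label{conc}
\log s_\alpha(1^N)\le\tfrac{2N}{k}\log s_\alpha(1^k)\quad\text{if}\quad 2\ell(\alpha)\le k\le N.
\end{equation}

\begin{lemma}\label{phase}
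If $G=SU(N)$, $\ell\le N/8$ and $|\lambda|\ne|\mu|$, then $\eta\ge\chi(1)^{1/8}$.
\end{lemma}

\begin{proof}
Take an even $k\in[N/4,N/2]$ and a scalar $g_0=\zeta$ with $\zeta^{|\lambda|-|\mu|}=-1$. Average \eqref{branch} over all $g_1\in U(N-k)$ with $\det g_1=\zeta^{-k}$. The result is $-s_\lambda(1^k)s_\mu(1^k)$. Now use \eqref{dimle} and \eqref{conc}.
\end{proof}

\subsection{The three ranges}
Theorem \ref{main} follows from the next three propositions. In each of them $N$ is sufficiently large.

\begin{proposition}\label{PA}
There is $\varepsilon_1>0$ such that \eqref{goal} holds if $\ell,L\le\varepsilon_1N$ and $\chi$ is not the adjoint character of $SU(N)$.
\end{proposition}

\begin{proposition}\label{PB}
For each $\varepsilon_1>0$ there is $\varepsilon_2\in(0,\varepsilon_1]$ such that \eqref{goal} holds, with $c=c(\varepsilon_1)$, if $L\ge\varepsilon_1N$ and $\ell\le\varepsilon_2N$.
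\end{proposition}

\begin{proposition}\label{PC}
For each $\varepsilon_2>0$, \eqref{goal} holds, with $c=c(\varepsilon_2)$, if $\ell\ge\varepsilon_2N$.
\end{proposition}

\section{Real zeros of Schur functions}

Let $\lambda$ be a partition of $m\ge1$, with hook lengths $h(\square)$ and largest hook length $a$. Put
$$
\Gamma=\sum_{\square\in\lambda}\log\frac{ea}{h(\square)}\ \ge\ m .
$$
We regard symmetric functions as polynomials in $t=(t_1,t_2,\dots)$, where $jt_j$ is the $j$-th power sum. Define
$$
\mathcal B(t)=\sum_{\alpha\subset\lambda}|s_{\lambda/\alpha}(t)|.
$$
This measures the size of $s_\lambda$ near $t$. The goal of this section is the following theorem.

\begin{theorem}\label{zeros}
There is $m_0$ such that for $m\ge m_0$ and $R\ge1$ there exists a real vector $t=(t_1,\dots,t_4,0,\dots)$ with
$$
|t_j|\le aR^j,\qquad s_\lambda(t)=0,\qquad \log\mathcal B(t)\ge cm\log R-C\Gamma .
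$$
\end{theorem}

\subsection{Realization by eigenvalues}
Call $t$ {\bf $A$-bounded} if $|\sum t_jz^j|\le A$ for $|z|\le2$.

\begin{lemma}\label{real}
Let $t$ be $A$-bounded and let $K\ge\max(a,3A+2)$ be an integer. Then there is a $K$-tuple $y$ of points in the unit disk with $s_{\nu/\alpha}(t)=s_{\nu/\alpha}(y)$ for all $\alpha\subset\nu\subset\lambda$. If $t$ is real, the same holds for a tuple $y$ consisting of $K+1$ pairs $z,z^{-1}$ on the unit circle.
\end{lemma}

\begin{proof}
Let $q_K$ be the Taylor polynomial of degree $K$ of $q=\exp(-\sum t_jz^j)$. For $|z|\le1$, Cauchy's estimate gives $|q-q_K|\le e^A2^{-K}<e^{-A}\le|q|$. So $q_K=\prod(1-y_iz)$ with $|y_i|<1$. The functions $s_{\nu/\alpha}$ are polynomials in the first $a$ elementary symmetric functions, which proves the first claim.

For real $t$ use instead the palindromic polynomial $q_K(z)+z^{2K+2}q_K(1/z)$. It agrees with $q$ up to degree $K$. It has no zeros for $|z|<1$, since there $|z^Kq_K(1/z)|\le|q_K(z)|$. So all its zeros lie on the unit circle.
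\end{proof}

In particular, for complex $t=(t_1,\dots,t_4)$ and $K=92a$ we have
\begin{equation}\label{major}
|s_{\nu/\alpha}(t)|\le s_{\nu/\alpha}(1^K)\quad\text{if all }|t_j|\le a.
\end{equation}

\subsection{Existence of a zero}
Put $\kappa=a^2/m\ge1$.

\begin{lemma}\label{kp}
There is a real $u=(u_1,u_2,u_3,1)$ with $1\le u_3\le2$, $|u_1|+|u_2|\le C\kappa^6$ and $s_\lambda(au)=0$.
\end{lemma}

\begin{proof}
Let $P(u)$ be the multiple of $s_\lambda(au)$ that is monic (of degree $m$) in $u_1$, and put $r=\max_{j\ge2}|u_j|^{1/j}$. Let $f^{\lambda/\nu}$ be the number of standard tableaux of shape $\lambda/\nu$. Then
$$
s_\lambda(t)=\sum_{\nu\subset\lambda}\frac{f^{\lambda/\nu}\,t_1^{m-|\nu|}}{(m-|\nu|)!}\,s_\nu(0,t_2,t_3,t_4).
$$
For $t=au$, \eqref{major} and the hook-content formula bound the last factor by $f^\nu(93ar)^{|\nu|}/|\nu|!$. Since $\sum_{|\nu|=j}f^{\lambda/\nu}f^\nu=f^\lambda$, we obtain $|P(u)|\le(|u_1|+93r)^m$ for all complex $u_1$.

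Put $f=\frac1m\log|P|$ and $g=f-\log|u_1|$. As a function of $\zeta=1/u_1$, $g$ is subharmonic, vanishes at $\zeta=0$, and is at most $\log(1+93r|\zeta|)$. By the Riesz decomposition, a subharmonic function $v\le A$ on $|\zeta|\le4\varrho$ with $v(0)=0$ satisfies $\int_{-\varrho}^{\varrho}|v|\le CA\varrho$. Hence for every $X>0$
$$
\int_{X\le|u_1|\le2X}|g|\,du_1\le CX\log(1+Cr/X).
$$
Summing over dyadic intervals, we get for $X\ge r$
\begin{equation}\label{L1}
\int_{X\le|u_1|\le2X}|g|\,du_1\le Cr,\qquad \int_{|u_1|\le2X}|g|\,du_1\le Cr\log(2X/r).
\end{equation}

Schur functions are KP tau functions (see \cite{MJD}). Thus, away from the zeros of $s_\lambda$, the function $F=\log|s_\lambda(t)|$ satisfies
$$
F_{1111}+6F_{11}^2+3F_{22}-4F_{13}=0,
$$
where subscripts denote partial derivatives. In the variables $u$ this reads
\begin{equation}\label{KP}
6f_{11}^2=-\tfrac1mf_{1111}-\kappa(3f_{22}-4f_{13}).
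\end{equation}

Set $u_4=1$, let $Y$ be large, and put $X=Y^2$. Suppose that $P$ has no zeros in the box $|u_1|\le2X$, $|u_2|\le2Y$, $1\le u_3\le2$. In this box $1\le r\le2\sqrt Y$. Fix smooth functions $\psi,\xi\ge0$ such that $\psi$ equals $1$ on $[-1,1]$ and is supported in $(-2,2)$, and $\xi\ne0$ is supported in $(1,2)$. Integrate \eqref{KP} against $\phi=\psi(u_1/X)\psi(u_2/Y)\xi(u_3)$. Since $\log|u_1|$ does not depend on $u_2,u_3$, integration by parts gives
$$
6\int f_{11}^2\phi=-\frac1m\int f\phi_{1111}-3\kappa\int g\phi_{22}+4\kappa\int g\phi_{13}.
$$
The functions $\phi_{1111}$ and $\phi_{13}$ vanish for $|u_1|<X$. So by \eqref{L1} the three integrals on the right are $O(Y^{-5}\log Y)$, $O(Y^{-1/2}\log Y)$ and $O(Y^{-1/2})$ respectively.

On the other hand, let $|u_2|\le1$, so that $r\le2$. Integrating by parts and using \eqref{L1}, we find for $2\le X_0\le X/2$
$$
\int f_{11}\,\xi(u_1/X_0)\,du_1=-\frac1{X_0}\int\frac{\xi(x)}{x^2}dx+O(X_0^{-2}).
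$$
Fixing a large absolute constant $X_0$ and applying the Cauchy--Schwarz inequality, we get $\int f_{11}^2\phi\ge c$. Thus $c\le C\kappa Y^{-1/2}\log Y$. This is false when $Y$ is a large absolute multiple of $\kappa^3$, so the box contains a zero.
\end{proof}

\subsection{The size of $s_\lambda$ near a point}
Let $w_j$ be the number of hook lengths of $\lambda$ divisible by $j$. Recall (\cite{JK}, \S2.7) that the $j$-core $\gamma$ of $\lambda$ has $m-jw_j$ boxes. Moreover, at a point $t$ whose only nonzero coordinate is $t_j$, the Murnaghan--Nakayama rule and the hook formula for the $j$-quotient give
\begin{equation}\label{core}
|s_{\lambda/\gamma}(t)|=|t_j|^{w_j}\prod_{j\mid h(\square)}\frac{j}{h(\square)}\ \ge\ (|t_j|/a)^{w_j}.
\end{equation}

\begin{lemma}\label{growth}
Let $R\ge1$ and $t=(t_1,\dots,t_4)$ with $|t_i|\le aR^i$. Then for each $j\le4$
$$
\mathcal B(t)\ge e^{-C\Gamma}R^{cw_j}\Big(\frac{|t_j|}{aR^j}\Big)^{w_j}.
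$$
\end{lemma}

\begin{proof}
Equip the span of the $s_\nu$, $\nu\subset\lambda$, with the $\ell^1$-norm in this basis. Translation by $t$ acts by $T(t)s_\nu=\sum_\alpha s_{\nu/\alpha}(t)s_\alpha$. Let $T_d(t)$ be the component of $T(t)$ that lowers the degree by $d$. All these operators commute, and $\|T_d(t)s_\lambda\|\le\mathcal B(t)$. With $K=92a$, the hook-content formula gives
$$
\sum_\alpha s_{\nu/\alpha}(1^K)\le s_\nu(1^{2K})\le s_\lambda(1^{3K})\le e^{C\Gamma}.
$$
So $\|T_d(t)\|\le R^de^{C\Gamma}$, by \eqref{major} and homogeneity.

Let $\zeta$ be a primitive $12$-th root of unity. The numbers $\zeta,\zeta^2,\zeta^3,\zeta^4$ have distinct orders. Multiply the minimal polynomials of the three numbers $\zeta^i$ with $i\ne j$, and add a large multiple of $1+z+\dots+z^{11}$. This yields a polynomial with nonnegative integer coefficients that vanishes at these three numbers but not at $\zeta^j$. In other words, there are roots of unity $\zeta_1,\dots,\zeta_s$, depending only on $j$, with
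$$
\sum_l\zeta_l^i=0\quad(1\le i\le4,\ i\ne j),\qquad \sigma:=\sum_l\zeta_l^j\ne0.
$$
Let $t'$ have $j$-th coordinate $\sigma t_j$ and all other coordinates zero. Then $t'$ is the sum of the vectors $(\zeta_l^it_i)_{i\le4}$, so
$$
T_d(t')=\sum_{d_1+\dots+d_s=d}\ \prod_l\zeta_l^{d_l}\,T_{d_l}(t).
$$
Apply this to $s_\lambda$ with $d=jw_j$. In each term, let the factor with the largest $d_l$ act first; this $d_l$ is at least $d/s$. Using \eqref{core} on the left, we get
$$
(|\sigma t_j|/a)^{w_j}\le(m+1)^s\,\mathcal B(t)\,R^{d-d/s}e^{Cs\Gamma}.
$$
Since $\Gamma\ge m$, the lemma follows.
\end{proof}

\begin{lemma}\label{hooks}
(i) If $m$ is large enough, then $\max(w_3,w_4)\ge m/20$.

(ii) If $w_2<m/4$, then $m\log\kappa\le C\Gamma$.
\end{lemma}

\begin{proof}
(i) Let $S=\{\lambda_i-i: i\ge1\}$. The number of hooks of length $h$ is $N_h=\#\{s\in S:s-h\notin S\}$. Hence $N_{h+h'}\le N_h+N_{h'}$. Also $N_1\le\sqrt{2m}$, so $N_1+\dots+N_5\le15\sqrt{2m}$. Write each $h\ge6$ as $7p+i$ with $6\le i\le12$, and fix expressions $i=3u_i+4v_i$ with integers $u_i,v_i\ge0$. Then $N_h\le N_{3(p+u_i)}+N_{4(p+v_i)}$. Summing over $h$ gives $m\le15\sqrt{2m}+7(w_3+w_4)$.

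(ii) The $2$-core is a staircase with more than $m/2$ boxes and side at most $\sqrt{2m}$. A box with hook length above $32\sqrt m$ lies in a row or column of $\lambda$ longer than $16\sqrt m$. There are at most $\sqrt m/8$ such rows and columns, and they contain fewer than $m/4$ boxes of the staircase. So at least $m/4$ hook lengths are at most $32\sqrt m$, whence $\Gamma\ge\frac m8\log\kappa-Cm$.
\end{proof}

\subsection{Proof of Theorem \ref{zeros}}
Take $u$ from Lemma \ref{kp} and let $\varrho=\max_j|u_j|^{1/j}$, so that $1\le\varrho\le C\kappa^6$. Put $t_j=au_j(R/\varrho)^j$. Then $|t_j|\le aR^j$, and $s_\lambda(t)=0$ by homogeneity. By Lemma \ref{growth} it suffices to find $j$ with
$$
w_j\ge m/20\quad\text{and}\quad(|u_j|/\varrho^j)^{w_j}\ge e^{-C\Gamma}.
$$
If $w_2<m/4$ or $\varrho\le2$, then $\varrho^{4m}\le e^{C\Gamma}$ (by Lemma \ref{hooks}(ii) in the first case), and we take $j\in\{3,4\}$ from Lemma \ref{hooks}(i). Otherwise $\varrho^j=|u_j|$ for some $j\in\{1,2\}$. This $j$ works because $w_1=m$ and $w_2\ge m/4$. \qed

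\section{The bound for small diagrams}

We prove Proposition \ref{PA}. Let $\varepsilon_1\le1/1200$. In type $A$ we may assume that $|\lambda|=|\mu|$, by Lemma \ref{phase}. We may also assume that $s_\lambda(1^N)\ge s_\mu(1^N)$, by passing to $\bar\chi$. We use the notation of Section 3 for $\lambda$, so $a\le2\varepsilon_1N$. By \eqref{dimle} and the hook-content formula,
\begin{equation}\label{dimA}
\log\chi(1)\le2\Gamma+2m\log(N/a).
\end{equation}

\subsection{From zeros to negative values}

\begin{lemma}\label{zeroneg}
If $t$ is real and $N/20$-bounded, and $s_\lambda(t)=0$, then $\eta\ge C^{-m}\mathcal B(t)$.
\end{lemma}

\begin{proof}
By Lemma \ref{real} there are an even $k\le N/2$ and a diagonal element $g_0$, with eigenvalues in inverse pairs, such that $s_{\lambda/\alpha}(g_0)=s_{\lambda/\alpha}(t)$ for all $\alpha$. By \eqref{branch}, the function $U(g_1)=\chi(g_0,g_1)$ on $H_k$ equals $\sum v_\alpha v'_\beta\chi_{[\alpha,\beta]}$. Here $v_\alpha=s_{\lambda/\alpha}(t)$, the numbers $v'_\beta$ are real, and $v'_\mu=1$. Since $v_\emptyset=0$, the function $U$ has mean zero. So $\|\RE U\|_1\le2\eta$ by \eqref{test}.

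In types $B,C,D$ we have $\|\RE U\|_2^2=|v|^2$. In type $A$ we have $\|\RE U\|_2^2=\frac12(|v|^2|v'|^2+(v,v')^2)$. There are at most $2^m$ partitions $\alpha\subset\lambda$, so in all cases $\|\RE U\|_2\ge C^{-m}\mathcal B(t)$.

The Killing metric on $H_k$ has Ricci curvature $1/4$. By the Bakry--\'Emery theorem \cite{BE}, $e^{s\Delta}$ is therefore a contraction from $L^2$ to $L^4$ for $s=2\log3$. The Casimir eigenvalue of each $\chi_{[\alpha,\beta]}$ occurring in $\RE U$ is at most $Cm(L+N)/N\le Cm$. Hence $\|\RE U\|_4\le C^m\|\RE U\|_2$. By H\"older's inequality,
$$
\|\RE U\|_1\ge\|\RE U\|_2^3/\|\RE U\|_4^2\ge C^{-m}\|\RE U\|_2. \qedhere
$$
\end{proof}

\begin{lemma}\label{gam}
If $m\ge2$, then $\log\eta\ge\Gamma-Cm$.
\end{lemma}

\begin{proof}
We have $s_{\lambda/\alpha}(-t)=\pm s_{\lambda'/\alpha'}(t)$. So in choosing $t$ for Lemma \ref{zeroneg} we may assume that $l:=\ell(\lambda)\ge\lambda_1$. Then $l-1\ge a/4$. Let $t$ correspond to $l-1$ variables equal to $1/4$. This $t$ is $l$-bounded, and $s_\lambda(t)=0$.

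Let $\nu$ be $\lambda$ without its last row. By the Pieri rule, $\mathcal B(t)\ge s_{\lambda/(\lambda_l)}(t)\ge4^{-m}s_\nu(1^{l-1})$. In the hook-content formula for $s_\nu(1^{l-1})$, a column of length $p$ contributes at least $(l-1)(l-2)\cdots(l-p)\ge((l-1)/e)^p$ to the numerator. The hook lengths of $\nu$ are at most those of $\lambda$. The last row of $\lambda$ contributes $(ea)^{\lambda_l}/\lambda_l!\le e^{ea}\le C^m$ to $e^\Gamma$. Therefore $\mathcal B(t)\ge C^{-m}e^\Gamma$.
\end{proof}

\subsection{Proof of Proposition \ref{PA}}
First let $m\ge m_0$, where we assume $m_0\ge2$. Apply Theorem \ref{zeros} with $R=(N/600a)^{1/4}\ge1$. The resulting $t$ is $N/20$-bounded, so Lemma \ref{zeroneg} gives
$$
\log\eta\ge cm\log(N/a)-C_1\Gamma
$$
with an absolute constant $C_1$. Add to this $C_1+1$ times the inequality of Lemma \ref{gam}:
$$
(C_1+2)\log\eta\ge\Gamma+cm\log(N/a)-Cm .
$$
For small $\varepsilon_1$ the last term is absorbed by half of the preceding one. Now \eqref{goal} follows from \eqref{dimA}.

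Next let $2\le m<m_0$, so that $\chi(1)\le N^{2m_0}$. If $\lambda$ is not a hook, take $t_a=cN$ and all other $t_j=0$. Then $s_\lambda(t)=0$, because $a<m$ and $w_a=1$. Also $\mathcal B(t)\ge cN$ by \eqref{core}. If $\lambda$ is a hook, take $t_1=cN^{1/a}$ and choose $t_a$ so that $s_\lambda(t)=f^\lambda t_1^a/a!\pm t_a=0$, the other $t_j$ being zero. Then $\mathcal B(t)\ge t_1$. In both cases $t$ is $N/20$-bounded for small $c$, and Lemma \ref{zeroneg} gives $\eta\ge cN^{1/m_0}$.

Finally, if $m=1$, then $\chi$ is either the excluded adjoint character or the character of $V$. In the latter case $\eta\ge N-2$. \qed

\section{The bound for long rows}

We prove Proposition \ref{PB}. The constants in this section do not depend on $\varepsilon_2$, which will be chosen small. Put $\tau=N\log(2+L/N)$.

Let $\Sigma$ be the simplex of real weights $\sum x_l\varpi_l$ with $x_l\ge0$ and $\sum x_l=L$, where $l$ runs over the columns of depth at most $\ell$. It contains $\Lambda$. Let $\Theta$ be the affine function on $\Sigma$ that equals $i\tau$ at a vertex $L\varpi_l$ of depth $i$. Let $D$ be Weyl's dimension polynomial. At such a vertex $D\le\binom{N+L}{N}^i$, so $\log D\le C\Theta$.

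\subsection{The principal specialization}
For a point $\Omega\in\Sigma$, let $s_u$ be the coordinates of $\Omega+\rho$. We choose an element $g\in G$ just past the first zero of $\chi$ on a principal one-parameter subgroup, and write $\theta=\pi/M$.

In type $A$ put $M=s_1-s_N-\frac12=L+N-\frac32$, and let $g$ have eigenvalues $e^{i\theta(2j-N-1)}$, $1\le j\le N$. By the Weyl character formula, for integral $\Omega$
\begin{equation}\label{prodA}
\chi_\Omega(g)=\prod_{u<v}\frac{\sin(s_u-s_v)\theta}{\sin(v-u)\theta}.
\end{equation}

In the other types put $M=s_1-\frac14=L+\rho_1-\frac14$. Let $g$ have rotation angles $j\theta$ in types $B,C$, and $(j-\frac12)\theta$ in type $D$, for $1\le j\le n$. Put $\omega(x)=\sin x$ in types $B,C$ and $\omega(x)=\cos(x/2)$ in type $D$. The determinants in the Weyl character formula are of Vandermonde type, and
\begin{equation}\label{prodB}
\chi_\Omega(g)=\prod_u\frac{\omega(s_u\theta)}{\omega(\rho_u\theta)}\prod_{u<v}\frac{\sin\frac{(s_u+s_v)\theta}2\,\sin\frac{(s_u-s_v)\theta}2}{\sin\frac{(\rho_u+\rho_v)\theta}2\,\sin\frac{(\rho_u-\rho_v)\theta}2}.
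\end{equation}

In both formulas exactly one factor is negative, namely $\sin(s_1-s_N)\theta$ or $\omega(s_1\theta)$, and this factor is constant on $\Sigma$. Let $Q(\Omega)$ be the absolute value of the product, for any $\Omega\in\Sigma$. Then $\eta\ge Q(\Lambda)$. The functions $\sin x$, $\frac{\sin x}{x}$ and $\cos\frac x2$ are log-concave on $(0,\pi)$. Hence $\log Q$ and $\log(Q/D)$ are concave on $\Sigma$.

We will show that
\begin{equation}\label{two}
\log Q\ge-C\Theta\ \text{ at the vertices of }\Sigma,\qquad \log Q(\Lambda)\ge c\,\Theta(\Lambda).
\end{equation}
By concavity, the first inequality gives $\log(Q/D)\ge-C\Theta$ on all of $\Sigma$. With the second, this yields $\log D(\Lambda)\le C\log Q(\Lambda)$, which proves the proposition.

\subsection{Types $B,C,D$}
By concavity it suffices to prove $\log Q\ge c\Theta$ at a vertex $L\varpi_i$. There $s_u=M-(u-\frac54)$ for $u\le i$, and $s_u=\rho_u$ for $u>i$. For $u\le i<v$, the factor of \eqref{prodB} is
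$$
\frac{\cos\rho_v\theta-\cos s_u\theta}{\cos\rho_v\theta-\cos\rho_u\theta}\ \ge\ \frac{1-\cos s_u\theta}{1-\cos\rho_u\theta}=\frac{\sin^2(s_u\theta/2)}{\sin^2(\rho_u\theta/2)}.
$$
We have $\sin(s_u\theta/2)\ge1-C\varepsilon_2^2$. Since $L\ge\varepsilon_1N$, we also have $\sin(\rho_u\theta/2)\le e^{-c\tau/N}$. So for small $\varepsilon_2$ each of these $i(n-i)$ factors is at least $e^{c\tau/N}$.

For $u<v\le i$ the factor is at least $c(u+v)/N$. For $u\le i$ the factor involving $\omega$ is at least $c/M$ in absolute value. All other factors equal $1$. Therefore
$$
\log Q\ge ci\tau-Ci^2\log(CN/i)-Ci\log M .
$$
Since $i\le\varepsilon_2N$, this is at least $ci\tau/2$ for small $\varepsilon_2$ and large $N$.

\subsection{Type $A$}
At a vertex $L\varpi_i$, the numerators of \eqref{prodA} with $u\le i<v$ are $\sin(N-(v-u)-\frac32)\theta$. The numbers $N-(v-u)$ and $v-u$ run over the same multiset. So
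\begin{equation}\label{vert}
Q(L\varpi_i)=\prod_{u\le i<v}\frac{|\sin(v-u-\frac32)\theta|}{\sin(v-u)\theta}\ge\prod_{u\le i<v}\frac{|v-u-\frac32|}{v-u}\ge N^{-Ci}.
\end{equation}
By symmetry the same holds at $L\varpi_{N-i}$. This proves the first part of \eqref{two}.

By Lemma \ref{phase} we may assume that $\Lambda$ lies in the section $|\lambda|=|\mu|$ of $\Sigma$. By concavity it suffices to prove $\log Q\ge c\Theta$ at the vertices of this section. These are the points
$$
\Omega=(L-b)\varpi_i+b\varpi_{N-j}\quad\text{with}\quad i(L-b)=jb .
$$
By symmetry let $i\le j$. Then $b\le L/2$, $2jb\ge iL$ and $\Theta(\Omega)\le2i\tau$.

We first estimate $Q$ at the midpoint $\Omega_0=\frac L2(\varpi_i+\varpi_{N-j})$. For $u\le i$, the factors with $i<v\le N-j$ contribute $F(L/2)-F(0)$ to $\log Q$, where
$$
F(x)=\sum_{v=i+1}^{N-j}\log\sin(x+v-u)\theta .
$$
The function $F$ is symmetric about a point $x_0$ with $|x_0-L/2|\le2\ell$, and $F''\le-(N-2\ell)\theta^2$. Hence
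$$
F(L/2)-F(0)\ge\tfrac12(F(x_0)-F(0))\ge cN.
$$
If $L/N$ is large, each summand gains at least $\log(L/CN)$. So $F(L/2)-F(0)\ge c\tau$ in all cases. By symmetry, each $v>N-j$ gives the same gain.

A pair $u\le i$, $v>N-j$ contributes a factor at least $cw/N$, where $w=N-(v-u)$. The remaining factors equal $1$. Thus, for small $\varepsilon_2$,
$$
\log Q(\Omega_0)\ge c(i+j)\tau-Cij\log(CN/j)\ge cj\tau/2 .
$$
Finally, $\Omega=(1-\frac{2b}L)L\varpi_i+\frac{2b}L\Omega_0$. Concavity and \eqref{vert} give
$$
\log Q(\Omega)\ge c\,\tfrac{jb}{L}\tau-Ci\log N\ge c'i\tau
$$
for some $c'>0$. This completes the proof of Proposition \ref{PB}. \qed

\section{The bound for long columns}

We prove Proposition \ref{PC}. Fix an even $k_0\in[\varepsilon_2N/200,\varepsilon_2N/100]$. Throughout, $k$ is even and $k_0\le k<N/2$.

For a dominant weight $\Omega$, let $\sigma_k(\Omega)$ be the number of its columns of depth greater than $k$. Thus $\sigma_k(\Omega)=\Omega_{k+1}-\Omega_{N-k}$ in type $A$, and $\sigma_k(\Omega)=\Omega_{k+1}$ otherwise. Put $J=\sigma_{k_0}(\Lambda)\ge1$.

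\subsection{A family of positive measures}
The character $\det(1+g_1)$ of the $H_k$-module $E=\wedge^\bullet\mathbb C^{N-k}$ is real, and it is nonnegative in types $B,C,D$. So $\pi=\det(1+g_1)^b\,dg_1$ is a positive measure on $H_k$ for every integer $b\ge0$, provided that $b$ is even in type $A$. Put
$$
I_b(\Omega)=\int\chi_\Omega\,d\pi=\dim{\rm Hom}_{H_k}(V_\Omega,E^{\otimes b}).
$$
In type $D$ this is unchanged when $\Omega_n$ changes sign, so we may treat $\Omega$ as a partition.

\begin{lemma}\label{mult}
Let $0\le b\le k$.

(i) If $\sigma_k(\Omega)>b$, then $I_b(\Omega)=0$.

(ii) If $\sigma_k(\Omega)\le b$, then $I_b(\Omega)\ge e^{c_1N\sigma_k(\Omega)}$, where $c_1=c_1(\varepsilon_2)>0$.

(iii) If $\sigma_k(\Omega)=0$ and $\Omega$ has a column $\varpi_{k/2}$, then $I_0(\Omega)\ge\binom k{k/2}$.

(iv) If $b\ge1$, then $\pi(H_k)\le(CN/b)^{Cb^2}$.
\end{lemma}

\begin{proof}
(i) By the classical interlacing rules (\cite{GW}, Chapter 8), the highest weight $\gamma$ of any $H_k$-component of $V_\Omega$ satisfies $\gamma_1\ge\Omega_{k+1}$. In type $A$ it also satisfies $\gamma_{N-k}\le\Omega_{N-k}$. So $\gamma$ has more than $b$ columns, whereas the components of $E^{\otimes b}$ have at most $b$.

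(ii), (iii) We use that $\bigoplus_\Omega V_\Omega$ is an integral domain under the Cartan product. For a column of depth $l\le k$, the corresponding module has at least $\binom kl$ independent $H_k$-invariants. This is clear from the exterior powers of $V$; in type $C$ one takes the difference of the dimensions of the invariants in $\wedge^lV$ and $\wedge^{l-2}V$. Multiplying such invariants proves (iii).

Now put $k'=k$ in type $A$ and $k'=k/2$ otherwise, so that $SL_{k'}$ commutes with $H_k$ in the complexified group. Let $j=\lfloor k'/2\rfloor$. If $\varpi_l$ has depth greater than $k$, then $V_{\varpi_l}$ has an extreme weight vector which is a highest weight vector for $SL_{k'}\times H_k$, and whose first $k'$ weight coordinates are $(1^j,0^{k'-j})$ in type $A$ and $(1^j,(-1)^{k'-j})$ otherwise. Its $H_k$-weight is the highest weight of a component of $E$.

Multiply these vectors over the $s=\sigma_k(\Omega)$ deep columns of $\Omega$. The $SL_{k'}$-module generated by the product consists of $H_k$-highest weight vectors of a single weight, and this is the highest weight of a component of $E^{\otimes s}\subset E^{\otimes b}$. By Weyl's formula the dimension of this module is at least
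$$
\prod_{u\le j,\ v\le k'-j}\Big(1+\frac s{u+v-1}\Big)\ge(1+s/k)^{j^2}\ge e^{c_1Ns}.
$$
Multiplying by one nonzero invariant for each remaining column embeds it into $V_\Omega$. This proves (ii).

(iv) By skew Howe duality \cite{Ho}, $(E^{\otimes b})^{H_k}$ is a sum of at most $b+1$ irreducible modules over $\mathfrak{gl}_b$, $\mathfrak{so}_{2b}$ or $\mathfrak{sp}_{2b}$. Their highest weights have coordinates at most $N$ in absolute value. Now apply Weyl's dimension formula.
\end{proof}

\subsection{The gain from the deep columns}

\begin{lemma}\label{deep}
We have $\log\eta\ge cN\min(J,N)$.
\end{lemma}

\begin{proof}
Using Lemma \ref{mult}(iv), fix $\delta>0$ such that $\delta N\le k_0$ and $\pi(H_k)\le e^{c_1Nb/4}$ for all $b\le\delta N$.

\smallskip
{\it Case 1: $J>\delta N$.} Take $k=k_0$ and an even $b\in[\delta N/2,\delta N]$. Then $\int\chi\,d\pi=0$. Among the dominant weights with integer coordinates and $\sigma_k\le b$, let $\Omega$ be one nearest to $\Lambda$ in the Euclidean norm. (In type $A$ we work in $\mathbb Z^N$.)

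We claim that $\sigma_k(\Omega)\ge b/2$. Suppose not. The linear function $\sigma_k$ is $2$-Lipschitz, so $|\Lambda-\Omega|\ge b/4$. Move $\Omega$ a distance $b/8$ towards $\Lambda$ and round the coordinates towards zero. The result is dominant and has $\sigma_k\le3b/4+2\le b$. It is nearer to $\Lambda$ because $b/8>\sqrt N$, a contradiction.

Let $\gamma=\Omega-\Lambda$, and let $\psi$ be the class function whose restriction to the torus is the sum of $e^{\gamma'}$ over the Weyl group orbit of $\gamma$. By the Weyl character formula, $\chi\psi=\sum_{\gamma'}\chi_{\Lambda+\gamma'}$. A term with $\Lambda+\gamma'$ not dominant is either zero or $\pm\chi_{\Omega'}$, where $\Omega'+\rho$ is the dominant conjugate of $\Lambda+\rho+\gamma'$. Since $\Lambda+\rho$ is strictly dominant, $|\Omega'-\Lambda|<|\gamma|$. So these terms have integral zero, by the choice of $\Omega$ and Lemma \ref{mult}(i). Hence $\int\chi\psi\,d\pi\ge I_b(\Omega)$, and in the same way $\int\chi\bar\psi\,d\pi\ge0$. Therefore
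$$
\int\psi\,\RE\chi\,d\pi\ge\tfrac12e^{c_1Nb/2}.
$$
Since $|\psi|\le N^N$, \eqref{test} gives $\log\eta\ge cN^2$.

\smallskip
{\it Case 2: $J\le\delta N$, with $J\ge3$ in type $A$ and $J\ge2$ otherwise.} Let $b$ be the even one of $J-1,J-2$ in type $A$, and $b=J-1$ otherwise. Then $b\ge J/2$. Let $k\ge k_0$ be the largest even number with $\sigma_k(\Lambda)>b$. Again $\int\chi\,d\pi=0$.

We have $\sigma_k(\Lambda)-b\le2$, and by maximality of $k$ at least $\sigma_k(\Lambda)-b$ columns of $\Lambda$ have depth $k+1$ or $k+2$. Reduce the depth of exactly this many of them to $k$. This gives a weight $\Omega$ with $\sigma_k(\Omega)=b$, obtained from $\Lambda$ by adding or removing at most four boxes. So $V_\Omega$ occurs in $V_\Lambda\otimes(\mathbb C\oplus V\oplus V^*)^{\otimes4}$. The character $\psi$ of the second factor is real, and
$$
\int\psi\,\RE\chi\,d\pi=\int\psi\chi\,d\pi\ge I_b(\Omega)\ge e^{c_1Nb}.
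$$
Now \eqref{test} gives $\log\eta\ge\frac34c_1Nb-C\log N\ge cNJ$.

\smallskip
In the remaining cases $J\le2$. Choose $k\in\{4k_0,32k_0\}$ so that no column of $\Lambda$ has depth in $(k/4,2k]$; this is possible because one column has depth $\ell\ge100k_0$. Thus one or two columns have depth greater than $2k$, and the others have depth at most $k/4$. We take $b=0$, so that $\pi$ is the Haar measure of $H_k$ and $\int\chi\,d\pi=0$.

As usual, we view the coordinates $s_u$ of $\Lambda+\rho$ as particles. A column $\varpi_l$ corresponds to a hole with $l$ particles above it.

\smallskip
{\it Case 3: types $B,C,D$ and $J=1$.} On $H_k$ the character $\chi$ is the ratio of $\det(\sin s_u\theta_v)$, or $\det(\cos s_u\theta_v)$ in type $D$, to the same determinant for $\rho$. Multiplying by $\psi_q=\sum_v2\cos q\theta_v$ gives the sum of the terms in which one $s_u$ is replaced by $s_u\pm q$.

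Let $\varpi_l$ be the deep column. Its hole is at $r=\rho_l\ge0$. By Lemma \ref{mult}(i), a term has nonzero integral only if this hole is filled, and the particle filling it must come from $r+q$ or $|r-q|$. Let $d(x)$ be the value of $I_0$ on the weight obtained from $\Lambda$ by replacing $\varpi_l$ with $\varpi_x$. We put $d(x)=0$ for $x>k$.

Take $q=l-x$ with $k/2\le x\le k$. The source $r+q=\rho_x$ contributes $\pm d(x)$. If $r=0$ there is no other term. If $r>0$, the other source contributes $\pm d(x+2r)$: it is the site $q-r=\rho_{x+2r}$ when $x+2r\le k$, and otherwise it contributes nothing. In the latter situation, $r>0$, we obtain
$$
\Big|\int\psi_q\chi\,d\pi\Big|\ge d(x)-d(x+2r).
$$
Summing over $x=k/2,\ k/2+2r,\dots$, we see that for every $r\ge0$ some $q$ satisfies $|\int\psi_q\chi\,d\pi|\ge d(k/2)/k$. Since $|\psi_q|\le N$, Lemma \ref{mult}(iii) and \eqref{test} give $\log\eta\ge cN$.

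\smallskip
{\it Case 4: type $A$ and $J\le2$.} Multiplication by $p_{-q}={\rm Tr}\,g^{-q}$ moves one particle down by $q$, with the sign of the resulting permutation. Suppose first that there are two deep columns $\varpi_{l_1},\varpi_{l_2}$ with $l_1\le l_2$ and holes at $r_1>r_2$. Replacing $\chi$ by $\bar\chi$ if necessary, assume that $l_1\le N-l_2$. Put
$$
x_1=k/2,\qquad x_2=\min(x_1+r_1-r_2,\ k+1).
$$
Define $q_1,q_2$ by requiring that the site $r_i+q_i$ have $x_i$ particles above it. All sites from $r_2$ to $r_1+q_1$, except $r_1$ and $r_2$, are occupied. Let $\psi=p_{-q_1}p_{-q_2}$.

A term of $\psi\chi$ has nonzero integral only if both deep holes are filled, and there are two ways to do this. The moves $r_1+q_1\to r_1$, $r_2+q_2\to r_2$ replace the deep columns by $\varpi_{x_1}$ and $\varpi_{x_2-1}$. They contribute at least $\binom k{k/2}$ in absolute value, by Lemma \ref{mult}(iii). The moves $r_1+q_2\to r_1$, $r_2+q_1\to r_2$ give the same term if $q_1=q_2$. If $q_1\ne q_2$, then $x_1+r_1-r_2>k+1$, so they leave a hole of depth greater than $k$ at $r_2+q_1$ and contribute zero.

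The deep holes of $\bar\chi$ are the same distance apart, and the upper one has $N-l_2\ge l_1$ particles above it. So the corresponding moves for $\bar\chi$ either contribute zero or induce the same permutation as for $\chi$. Thus $\int\psi\bar\chi\,d\pi$ is zero or has the same sign as $\int\psi\chi\,d\pi$, and
$$
\Big|\int\psi\,\RE\chi\,d\pi\Big|\ge\frac12\binom k{k/2}.
$$
If there is only one deep column, the same argument works with $l_1\le N-l_1$ and $\psi=p_{-q_1}$. Since $|\psi|\le N^2$, \eqref{test} gives $\log\eta\ge cN$.
\end{proof}

\subsection{Proof of Proposition \ref{PC}}
Write $\Lambda=\Lambda_0+[\alpha,\beta]$, where $\Lambda_0$ is the sum of the $J$ columns of depth greater than $k_0$. Then $\dim V_{\Lambda_0}\le2^{NJ}$ and $\ell(\alpha),\ell(\beta)\le k_0$. Take $k=4k_0$. By Lemma \ref{mult}(i), $\chi$ has mean zero on $H_k$.

By \eqref{branch}, the space of $H_k$-invariants in $V_{[\alpha,\beta]}$ has dimension $A=s_\alpha(1^k)s_\beta(1^k)$. Multiply it by the highest weight vector of $V_{\Lambda_0}$. This shows that some irreducible character $\psi$ of $H_k$ of degree at most $2^{NJ}$ occurs in $\chi$ at least $A$ times. So $\int_{H_k}\bar\psi\,\RE\chi\ge A/2$, and \eqref{test} gives $\eta\ge2^{-NJ-2}A$.

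On the other hand, $\chi(1)\le2^{NJ}A^C$ by \eqref{dimle} and \eqref{conc}. Hence $\log\eta\ge c\log\chi(1)-CNJ$. Lemma \ref{liyau} gives the same inequality with $CN^2$ in place of $CNJ$. Therefore
$$
\log\eta\ge c\log\chi(1)-CN\min(J,N).
$$
Adding a suitable multiple of the inequality of Lemma \ref{deep}, we obtain $\log\eta\ge c\log\chi(1)$. This proves Proposition \ref{PC}, and with it Theorem \ref{main}. \qed

\end{document}
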